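\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Mid}{Mid}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator*{\argmin}{arg\,min}


\begin{document}

\title{The Hamiltonian group with Hofer's metric is isometrically rigid}
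\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove for every closed connected symplectic manifold that its group of Hamiltonian diffeomorphisms, equipped with Hofer's metric, has only the obvious isometries. They are the compositions of translations, the inversion, and conjugations by symplectic or anti-symplectic diffeomorphisms. This solves the Mazur--Ulam problem of Hofer geometry. We also show that the Hofer metric space determines the symplectic manifold up to the sign of the symplectic form. The isometries are not assumed to be smooth in any sense, nor to respect the group law. The proof applies to every bi-invariant metric that agrees with Hofer's metric near the identity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}

Let $(M,\omega)$ be a symplectic manifold. All symplectic manifolds whose Hamiltonian groups we consider are closed, connected and of positive dimension. Hofer's metric on the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms is
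$$
d_H(f,g)=\inf\int_0^1\big(\max H_t-\min H_t\big)\,\dd t,
$$
where the infimum runs over the Hamiltonians $H$ with time-one map $f^{-1}g$. It is a bi-invariant metric \cite{Hofer,LM1}, see the book \cite{P} for background. An \emph{isometry} will always be a distance-preserving bijection.

Three kinds of isometries of $\Ham(M,\omega)$ are evident: the translations, the inversion $f\mapsto f^{-1}$, and the conjugations $f\mapsto\theta f\theta^{-1}$ with $\theta^*\omega=\pm\omega$. The problem whether there are others goes back to Lalonde and Polterovich, see \cite{LP} and \cite[Chapter 14]{P}. It asks for a non-linear version of the Mazur--Ulam theorem: is every isometry that fixes the identity a group automorphism, possibly after composition with the inversion?

Several neighbouring questions have been studied. Lalonde and Polterovich \cite{LP} investigated the isometries given by conjugation, and their bounded isometry conjecture about these maps was taken up for instance in \cite{Han,Pedroza}. Banyaga \cite[Chapter 7]{Banyaga} described the abstract group isomorphisms between Hamiltonian groups. The linear isometries of the oscillation norm on continuous functions were determined in \cite{GM,CS}. There is also a Mazur--Ulam theorem for metric groups \cite{HHMM}, which needs a metric expansion condition for point reflections as a hypothesis. To our knowledge, the full isometry group of Hofer's metric has not been determined for any closed symplectic manifold, not even for the two-sphere. Our main result determines it for all of them.

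\begin{theorem}\label{thm:main}
A map $\Phi:\Ham(M,\omega)\to\Ham(N,\omega')$ is an isometry of the Hofer metrics if and only if
\begin{equation}\label{eq:form}
\Phi(f)=g\circ\theta\circ f^{\eps}\circ\theta^{-1}\qquad\text{for all }f\in\Ham(M,\omega),
\end{equation}
where $g\in\Ham(N,\omega')$, $\eps\in\{1,-1\}$, and $\theta:M\to N$ is a diffeomorphism with $\theta^*\omega'=\pm\omega$. The triple $(g,\eps,\theta)$ is unique. In particular, an isometry that sends the identity to the identity is an isomorphism or an anti-isomorphism of groups.
\end{theorem}

It follows that the symplectic manifold can be recovered from the metric space alone.

\begin{corollary}\label{cor:recovery}
The metric spaces $(\Ham(M,\omega),d_H)$ and $(\Ham(N,\omega'),d_H)$ are isometric if and only if $(N,\omega')$ is symplectomorphic to $(M,\omega)$ or to $(M,-\omega)$.
\end{corollary}

We prove a more general statement. Call a bi-invariant metric $d$ on $\Ham(M,\omega)$ \emph{locally Hofer} if $d(\id,f)=d_H(\id,f)$ for all $f$ in some $C^\infty$-neighbourhood of the identity $\id$. By \cite[Theorems I and IV]{Oh}, the spectral metric is locally Hofer on rational, strongly semi-positive manifolds. These include the symplectically aspherical and the monotone ones.

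\begin{theorem}\label{thm:general}
Let $d$ and $d'$ be locally Hofer metrics on $\Ham(M,\omega)$ and $\Ham(N,\omega')$. Then every isometry $\Phi:(\Ham(M,\omega),d)\to(\Ham(N,\omega'),d')$ has the form \eqref{eq:form}.
\end{theorem}

Our main symplectic input is the local flatness of Hofer's metric \cite{BP,LM2,McDuff}: a $C^\infty$-neighbourhood of $\id$ is isometric to a convex subset of $C^\infty(M)/\R$ with the oscillation norm. Flatness does not reduce the problem to a linear one, for two reasons. First, a flat neighbourhood contains no Hofer ball, so an isometry might scatter it over the whole target. Second, the flat model does not depend on $\omega$, and every diffeomorphism of $M$ acts isometrically on $C^\infty(M)/\R$. So the local version of Theorem \ref{thm:main} is false.

The plan of the proof is adapted from the work of Balogh, Str\"oher, Titkos and Virosztek \cite{BSTV} on the generic rigidity of Wasserstein spaces. Their argument exploits that an isometry preserves the property of a metric ratio set of being a singleton, a device that appears already in \cite{GTV}. With it they recognize pairs of measures that differ by a multiple of a dipole $\delta_a-\delta_b$. They then spread the preservation of Dirac masses along a connected graph of such pairs, and they reach generic spaces by Baire's theorem.

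In our setting the dipoles appear as differentials of the distance function. In Section \ref{sec:between} we study the pairs of diffeomorphisms for which this happens, and we show that suitable intersections of their ratio sets are singletons. In Section \ref{sec:local} we apply Baire's theorem, this time to the base point in the group. The singleton property then shows that at a generic base point an isometry moves dipoles by a push-forward. In Section \ref{sec:global} we propagate this along chains of pairs, which removes the genericity and gives \eqref{eq:form}.

\subsection{Basic notions and notation}\label{subsec:notions}

We write $G=\Ham(M,\omega)$ and $E=C^\infty(M)/\R$, and we put $\|u\|=\max u-\min u$ for $u\in E$. The norms $|u|_{C^\ell}$ are computed in a fixed finite atlas for the representative with mean zero. Topological terms for $G$ and $E$ refer to the $C^\infty$-topology unless we say otherwise. The objects attached to $(N,\omega')$ carry a prime. The push-forward of a measure by a map $\alpha$ is denoted by $\alpha_\#$.

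Fix a Weinstein chart, that is, a symplectomorphism $\Psi$ from a neighbourhood of the diagonal in $(M\times M,(-\omega)\oplus\omega)$ onto a neighbourhood of the zero section in $T^*M$, with $\Psi(x,x)=0_x$. For $C^2$-small $u\in E$ the equation
\begin{equation}\label{eq:chart}
\Psi^{-1}(\dd_xu)=\big(\kappa_u(x),\,e(u)(\kappa_u(x))\big),\qquad x\in M,
\end{equation}
defines a diffeomorphism $\kappa_u$ of $M$ and an element $e(u)\in G$. Both are continuous in $u$ from the $C^1$-norm to the uniform topology. The flux group is discrete by Ono's theorem \cite{Ono}. Hence $G$ is closed in the diffeomorphism group, so it is a Polish group, and $e$ is a homeomorphism from an open neighbourhood of $0$ in $E$ onto an open neighbourhood of $\id$ in $G$, see \cite[Chapter 10]{MS}. We will use three properties of this parametrization.
\begin{itemize}
\item[(W1)] If $\dd_xu=\dd_xv$, then $\kappa_u(x)=\kappa_v(x)$, and $e(u)$ and $e(v)$ agree at this point.
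\item[(W2)] If $e(u)(a)=a$, then $\dd_au=0$ and $\kappa_u(a)=a$.
\item[(W3)] If $h_t=e(u_t)$ is a smooth path generated by the Hamiltonian $H_t$, and $K_t=H_t\circ h_t$, then $\partial_tu_t=K_t\circ\kappa_{u_t}$ in $E$.
\end{itemize}
The first two follow from \eqref{eq:chart}. The third is the Hamilton--Jacobi equation for the graphs of the $h_t$, which are moved by the Hamiltonian $(x,y)\mapsto H_t(y)$. Its sign depends on the sign convention for Hamiltonian vector fields, and we choose the convention that makes it correct as stated. For any Hamiltonian path $h_t$ we call $K_t=H_t\circ h_t$ its \emph{right Hamiltonian}. It is unchanged when the path is multiplied on the left by a fixed element of $G$.

By (W3), the path $t\mapsto e(tu)$, $0\le t\le1$, has Hofer length $\|u\|$. McDuff proved on every closed symplectic manifold that for small $u$ this path minimizes length among all paths with the same endpoints \cite[Proposition 1.8]{McDuff}; see also the formulation after Theorem IV in \cite{Oh}. Thus
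\begin{equation}\label{eq:mcduff}
d_H(\id,e(u))=\|u\|\qquad\text{for all $u$ in a neighbourhood of $0$ in $E$.}
\end{equation}
Local flatness is the following well-known consequence, whose short proof we include.

\begin{lemma}\label{lem:flat}
Let $d$ be a locally Hofer metric on $G$. There are $\ell\geq2$ and $r>0$ such that $d(e(u),e(v))=\|u-v\|$ for all $u,v$ in $V=\{u\in E:|u|_{C^\ell}<r\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:mcduff}, we have $d(\id,e(w))=\|w\|$ on a neighbourhood $V_1$ of $0$. Choose $V$ so that $e(V)^{-1}e(V)\subset e(V_1)$. Put $u_t=(1-t)u+tv$ and write $e(u)^{-1}e(u_t)=e(w_t)$. The paths $e(u_t)$ and $e(w_t)$ have the same right Hamiltonian $K_t=(v-u)\circ\kappa_{u_t}^{-1}$. Hence $\|w_1\|\le\|v-u\|$ by (W3).

Let $x$ be a maximum point and $y$ a minimum point of $v-u$. By (W1), the points $a=\kappa_{u_t}(x)$ and $b=\kappa_{u_t}(y)$ do not depend on $t$ and are fixed by every $e(w_t)$. Now (W2) and (W3) give
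$$
w_1(a)-w_1(b)=\int_0^1\big(K_t(a)-K_t(b)\big)\,\dd t=\|v-u\|.
$$
So $d(e(u),e(v))=\|w_1\|=\|v-u\|$.
\end{proof}

From now on $d$ and $d'$ are locally Hofer metrics on $G$ and $G'$, and we fix balls $V$ and $V'$ as in Lemma \ref{lem:flat}, with exponents $\ell$ and $\ell'$. A \emph{flat chart} is a map $V\to G$ of the form $u\mapsto f_0e(u)$ with $f_0\in G$. It preserves distances and has open image. In particular, $d$ is continuous on $G\times G$.

Three elements of $G$ are \emph{collinear} if one of their three mutual distances is the sum of the other two. The only ratio sets we need are those with ratio $1/2$, namely
$$
\Mid(f,h)=\big\{g\in G:\ d(f,g)\le\tfrac12d(f,h)\ \text{and}\ d(g,h)\le\tfrac12d(f,h)\big\}.
$$

\section{Metric betweenness detects coincidence points of Hamiltonian diffeomorphisms}\label{sec:between}

We say that $\varphi\in E$ is \emph{peaked at $(x,y)$} if $x$ is its only maximum point and $y$ is its only minimum point. Extrema are always meant to be global. For any $x\neq y$ there are arbitrarily small functions peaked at $(x,y)$.

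\begin{definition}\label{def:elementary}
A pair $(f,h)\in G\times G$ is \emph{elementary} if $f=f_0e(u)$ and $h=f_0e(v)$ in some flat chart, with $v-u$ peaked at some $(x,y)$. Its \emph{poles} are $(a,b)=(\kappa_u(x),\kappa_u(y))$, and its \emph{dipole} is the signed measure $D(f,h)=\delta_a-\delta_b$.
\end{definition}

The dipole is the differential of the distance, and so it does not depend on the chart.

\begin{lemma}\label{lem:variation}
Let $(f,h)$ be elementary with poles $(a,b)$. If $h_s$ is a Hamiltonian path with $h_0=h$ whose right Hamiltonian at $s=0$ is $K$, then
\begin{equation}\label{eq:variation}
\frac{\dd}{\dd s}\Big|_{s=0}d(f,h_s)=K(a)-K(b).
\end{equation}
Moreover, the condition of Definition \ref{def:elementary} holds, with the same poles, in every flat chart that contains $f$ and $h$.
\end{lemma}

\begin{proof}
Take any flat chart with $f=f_0e(u)$ and $h=f_0e(v)$, and put $P=\argmax(v-u)$ and $Q=\argmin(v-u)$. By (W3), $d(f,h_s)=\|v-u+sK\circ\kappa_v\|+o(s)$. The right derivative at $s=0$ is therefore
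\begin{equation}\label{eq:onesided}
\max_P(K\circ\kappa_v)-\min_Q(K\circ\kappa_v).
\end{equation}
In the chart of Definition \ref{def:elementary} this equals $K(a)-K(b)$ by (W1). Reversing the path gives the left derivative, and \eqref{eq:variation} follows.

In any other chart, \eqref{eq:onesided} must then equal $K(a)-K(b)$ for every $K$. Adding these identities for $K$ and $-K$ shows that every smooth function is constant on $P$ and on $Q$. So $P$ and $Q$ are singletons, and $\kappa_v$ maps them to $a$ and $b$.
\end{proof}

By (W1), the two members of an elementary pair agree at its poles. Also, if $(f,h)$ is elementary and $l\in G$, then $(h,f)$ and $(lf,lh)$ are elementary, and
\begin{equation}\label{eq:symmetries}
D(h,f)=-D(f,h),\qquad D(lf,lh)=D(f,h).
\end{equation}

Smooth Hofer geodesics are known to be generated, locally in time, by Hamiltonians with a fixed maximum point and a fixed minimum point \cite{BP,LM2}. The next proposition is a counterpart of this fact that involves no paths. It applies to elements that are far from each other in the $C^\infty$-topology, which is what we need in order to handle an arbitrary isometry.

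\begin{proposition}\label{prop:between}
\begin{itemize}
\item[(a)] Let $(f,h)$ be elementary with poles $(a,b)$, and let $g\in G$ be collinear with $f$ and $h$. Then $g(a)=f(a)$ and $g(b)=f(b)$.
\item[(b)] Let $(f_1,f_2)$ and $(f_3,f_4)$ be elementary, and assume that
$$d(f_1,f_4)=d(f_1,f_2)+d(f_2,f_3)+d(f_3,f_4).$$
Then $D(f_1,f_2)=D(f_3,f_4)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k_s$ be the Hamiltonian flow of an arbitrary $K\in C^\infty(M)$.

(a) Put $m=g^{-1}h$ and
$$
h_s=g\,k_s^{-1}m\,k_s=h\,(m^{-1}k_s^{-1}m)\,k_s.
$$
Then $h_0=h$, and $d(g,h_s)=d(g,h)$ by bi-invariance. Hence
$$
|d(f,g)-d(g,h)|\le d(f,h_s)\le d(f,g)+d(g,h)\qquad\text{for all }s.
$$
By collinearity, one of these inequalities is an equality at $s=0$. So $d(f,h_s)$ has an extremum there. The right Hamiltonian of $h_s$ at $s=0$ is $K-K\circ m$, and \eqref{eq:variation} gives
$$
K(a)-K(b)=K(m(a))-K(m(b)).
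$$
As $K$ is arbitrary and $a\ne b$, we get $m(a)=a$ and $m(b)=b$. Thus $g$ agrees with $h$, and hence with $f$, at both poles.

(b) We have $d(f_2k_s,f_3k_s)=d(f_2,f_3)$, and therefore
$$
d(f_1,f_2k_s)+d(f_4,f_3k_s)\ge d(f_1,f_4)-d(f_2,f_3),
$$
with equality at $s=0$. By \eqref{eq:variation}, the integral of $K$ against $D(f_1,f_2)+D(f_4,f_3)$ vanishes. The claim follows from \eqref{eq:symmetries}.
\end{proof}

This gives the singleton property on which the next section rests.

\begin{corollary}\label{cor:singleton}
Let $v\mapsto f_v$ be a flat chart and $u\in V$. Let $\cK$ be a set of peaked functions $\varphi$ with $u\pm\varphi\in V$, such that every point of $M$ is the maximum point of some $\varphi\in\cK$. Then
$$
\bigcap_{\varphi\in\cK}\Mid(f_{u-\varphi},f_{u+\varphi})=\{f_u\}.
$$
\end{corollary}

\begin{proof}
Clearly $f_u$ lies in the intersection. Let $g$ be any element of it, let $x\in M$, and choose $\varphi\in\cK$ with maximum point $x$. The pair $(f_{u-\varphi},f_{u+\varphi})$ is elementary, and $g$ is collinear with it. Proposition \ref{prop:between}(a) and (W1) show that $g$ and $f_u$ agree at $\kappa_u(x)$. Since $\kappa_u$ is onto, $g=f_u$.
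\end{proof}

\section{At a generic point an isometry acts on dipoles by a push-forward}\label{sec:local}

For the rest of the paper $\Phi:(G,d)\to(G',d')$ is an isometry. This section is devoted to the following analogue of the preservation of Dirac masses in \cite{BSTV}.

\begin{proposition}\label{prop:local}
There are an open dense set $\cU\subset G$, a locally constant function $\eps:\cU\to\{1,-1\}$, and homeomorphisms $\alpha_f:M\to N$ for $f\in\cU$, with the following properties.
\begin{itemize}
\item[(i)] The homeomorphisms $\alpha_f$ and $\beta_f:=\Phi(f)\circ\alpha_f$ depend continuously on $f\in\cU$ in the uniform topology.
\item[(ii)] Every $f\in\cU$ has a neighbourhood such that, whenever $h$ lies in it and $(f,h)$ is elementary, the pair $(\Phi(f),\Phi(h))$ is elementary and
$$
D(\Phi(f),\Phi(h))=\eps(f)\,(\alpha_f)_\#D(f,h).
$$
\end{itemize}
\end{proposition}

We derive it from three lemmas, which are proved in the subsections below. The first lets us read $\Phi$ in flat charts near a generic point.

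\begin{lemma}\label{lem:baire}
There is an open dense set $\cU\subset G$ with the following property. For every $f_0\in\cU$ there are a convex open neighbourhood $U\subset V$ of $0$, an element $g_*\in G'$, and a map $T:U\to V'$ with $C^{\ell'+1}$-bounded image, such that
$$
\Phi(f_0e(u))=g_*e'(Tu)\qquad\text{for all }u\in U.
$$
\end{lemma}

Fix such $f_0$, $U$, $g_*$ and $T$. The map $T$ need not be linear, but it satisfies $\|Tu-Tv\|=\|u-v\|$. By the Arzel\`a--Ascoli theorem it is therefore continuous into the $C^{\ell'}$-norm. We put
$$
f_u=f_0e(u)\quad(u\in U),\qquad g_w=\Phi^{-1}(g_*e'(w))\quad(w\in V'),
$$
so that
\begin{equation}\label{eq:mixed}
d(g_w,f_u)=\|w-Tu\|.
\end{equation}
A peaked function $\varphi$ is \emph{admissible at $u\in U$} if $u\pm\varphi\in U$. Whenever $u,u+\varphi\in U$ we write
$$
\Delta_u\varphi=T(u+\varphi)-Tu.
$$

\begin{lemma}\label{lem:projection}
There are a sign $\eps$ and a continuous map $U\times N\to M$, $(u,z)\mapsto\pi_u(z)$, such that
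\begin{equation}\label{eq:fibres}
\argmax(\eps\Delta_u\varphi)=\pi_u^{-1}(x),\qquad\argmin(\eps\Delta_u\varphi)=\pi_u^{-1}(y)
\end{equation}
whenever $\varphi$ is admissible at $u$ and peaked at $(x,y)$. In particular, every $\pi_u$ is onto.
\end{lemma}

\begin{lemma}\label{lem:injective}
Every $\pi_u$ is injective.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $\cU$ from Lemma \ref{lem:baire} and work near $f_0\in\cU$. By Lemmas \ref{lem:projection} and \ref{lem:injective}, the maps $\pi_u:N\to M$ are homeomorphisms that depend continuously on $u$. For $f=f_u$ put
$$
\eps(f)=\eps,\qquad\alpha_f=\kappa'_{Tu}\circ\pi_u^{-1}\circ\kappa_u^{-1}.
$$
Property (i) follows from the continuity of $T$ into the $C^{\ell'}$-norm, because composition and inversion of homeomorphisms between compact metric spaces are continuous operations.

Let $h$ be close to $f$, with $(f,h)$ elementary. By Lemma \ref{lem:variation}, $h=f_{u+\varphi}$ with $\varphi$ admissible at $u$, say peaked at $(x,y)$. By \eqref{eq:fibres}, $\eps\Delta_u\varphi$ is peaked at $(\pi_u^{-1}(x),\pi_u^{-1}(y))$. This is (ii).

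Every dipole occurs as $D(f,h)$ with $h$ arbitrarily close to $f$. So (ii) determines $\eps(f)$ and $\alpha_f$, and the definitions made near different points $f_0$ agree on overlaps.
\end{proof}

\subsection{Proof of Lemma \ref{lem:baire}}

\begin{proof}
Fix a smooth embedding $\iota$ of $N$ into a Euclidean space. The sets
$$
\cB=\{g\in G':|\iota\circ g-\iota|_{C^j}\le\rho\},\qquad j\ge1,\ \rho>0,
$$
form a neighbourhood basis of $\id$ in $G'$. We claim that they are closed for the metric $d'$.

Let $g_n\in\cB$, $g\in G'$ and $d'(g_n,g)\to0$. After passing to a subsequence, $g_n$ converges uniformly to a continuous map $g_\infty$. If $g_\infty\ne g$, there is a nonempty open set $B\subset N$ with $g^{-1}g_n(B)\cap B=\emptyset$ for all large $n$. However, Eliashberg and Polterovich showed that
$$
\inf\{d'(\id,m):\ m\in G',\ m(B)\cap B=\emptyset\}>0
$$
for every bi-invariant metric $d'$ and every nonempty open set $B$, see \cite{EP} and \cite[Section 2.4]{P}. Hence $g_\infty=g$. Uniform bounds on derivatives pass to a smooth uniform limit, since the derivatives converge as distributions. So $g\in\cB$, which proves the claim.

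Choose such a set $\cB$ inside $e'(\{w\in V':|w|_{C^{\ell'+1}}<1\})$. Since $G'$ is separable, countably many left translates of $\cB$ cover it. Their preimages under $\Phi$ cover $G$. These preimages are $d$-closed, and so they are closed in the $C^\infty$-topology. By Baire's theorem the union $\cU$ of their interiors is dense. Every $f_0\in\cU$ has a neighbourhood that $\Phi$ maps into a single translate $g_*\cB$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:projection}}

Let $\cC_x(u)$ be the set of functions that are admissible at $u$ and have maximum point $x$. We will repeatedly move the maximum point of a given $\varphi\in\cC_x(u)$. For $x'$ near $x$, choose diffeomorphisms $\tau_{x'}$ of $M$ that depend smoothly on $x'$, with $\tau_x=\id$ and $\tau_{x'}(x')=x$, and put
$$
\varphi^{x'}=\varphi\circ\tau_{x'}.
$$
Then $\varphi^{x'}$ depends continuously on $x'$ and $\|\varphi^{x'}\|=\|\varphi\|$. Moreover, $\varphi^{x'}\in\cC_{x'}(u')$ for $(x',u')$ close to $(x,u)$.

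The combinatorics of pairs of points in Steps 3 and 4 below is modelled on the linear theory \cite{GM,CS}. Corollary \ref{cor:singleton} replaces the surjectivity of $T$ onto an open set, which we do not know.

\begin{proof}
In Steps 1 to 4 we fix $u\in U$ and $z\in N$, and we write $\Delta=\Delta_u$ and $\cC_x=\cC_x(u)$. Define two sets of functions admissible at $u$ by
$$
A=\{\varphi:z\in\argmax\Delta\varphi\},\qquad B=\{\varphi:z\in\argmin\Delta(-\varphi)\}.
$$
Both are relatively closed in the set of admissible functions.

\smallskip
\emph{Step 1. Let $\cK=-\cK$ be a compact set of admissible functions that meets $\cC_x$ for every $x\in M$. Then $\cK$ meets both $A$ and $B$.}

Suppose that $\cK$ misses $B$. By symmetry of $\cK$, the point $z$ is not a minimum point of $\Delta\varphi$ for any $\varphi\in\cK$. By compactness there are $c>0$ and a neighbourhood $O$ of $z$ such that $\Delta\varphi\ge\min\Delta\varphi+c$ on $O$ for all $\varphi\in\cK$. Choose a nonconstant smooth function $w$ supported in $O$, with $0\le w\le c$ and $Tu+w\in V'$. The values of $\Delta\varphi-w$ lie between $\min\Delta\varphi$ and $\max\Delta\varphi$. So \eqref{eq:mixed} gives
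$$
d(g_{Tu+w},f_{u+\varphi})=\|\Delta\varphi-w\|\le\|\Delta\varphi\|=\|\varphi\|\qquad\text{for all }\varphi\in\cK.
$$
Since $\cK=-\cK$, the element $g_{Tu+w}$ lies in $\Mid(f_{u-\varphi},f_{u+\varphi})$ for every $\varphi\in\cK$. By Corollary \ref{cor:singleton} it equals $f_u$. This is impossible, as its distance from $f_u$ is $\|w\|>0$. The argument for $A$ is the same, with maxima in place of minima and $-c\le w\le0$.

\smallskip
\emph{Step 2. There are $x,\bar x\in M$ with $\cC_x\subset A\cup(-A)$ and $\cC_{\bar x}\subset B\cup(-B)$.}

Suppose that for every $x$ there is $\varphi_x\in\cC_x$ with $\pm\varphi_x\notin A$. The functions $\pm\varphi_x^{x'}$ are admissible and lie outside $A$ for all $x'$ in a compact neighbourhood of $x$. Finitely many of these neighbourhoods cover $M$. The corresponding functions form a set $\cK$ that contradicts Step 1. The same argument applies to $B$.

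\smallskip
\emph{Step 3. Any $\varphi_1\in A$ and $\varphi_2\in B$ have the same maximum point or the same minimum point.}

Let $\varphi_i$ be peaked at $(x_i,y_i)$, and suppose that $x_1\ne x_2$ and $y_1\ne y_2$. Then there is a smooth $\psi:M\to[0,1]$ that equals $1$ at $x_1,y_2$ and $0$ at $y_1,x_2$. For small $s>0$ put $w_s=\Delta(s\psi)$, so that $\|w_s\|=s$. Let $z_1$ be a minimum point of $\Delta\varphi_1$, and let $z_2$ be a maximum point of $\Delta(-\varphi_2)$. Since $\Delta$ preserves distances,
\begin{align*}
w_s(z)-w_s(z_1)&\ge\|\Delta\varphi_1\|-\|\Delta\varphi_1-w_s\|=\|\varphi_1\|-\|\varphi_1-s\psi\|=s+o(s),\\
w_s(z_2)-w_s(z)&\ge\|\Delta(-\varphi_2)\|-\|\Delta(-\varphi_2)-w_s\|=\|\varphi_2\|-\|\varphi_2+s\psi\|=s+o(s).
\end{align*}
Adding these gives $s\ge2s+o(s)$, a contradiction.

\smallskip
\emph{Step 4. There are a unique point $x$ and a unique sign $\eps$ with $A=B=\eps\cC_x$.}

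Take $x,\bar x$ from Step 2, and take three functions in $\cC_x$ with distinct minimum points. For some sign $\eps$, two of them lie in $\eps A$. Applying Step 3 with their multiples by $\eps$ gives $B\subset\eps\cC_x$. It follows that $\cC_{\bar x}\subset\cC_x\cup(-\cC_x)$, which forces $\bar x=x$. As $\cC_x$ and $-\cC_x$ are disjoint, Step 2 now gives $B=\eps\cC_x$. Then Step 3 yields $A\subset\eps\cC_x$, and Step 2 yields $A=\eps\cC_x$. Uniqueness holds because none of the sets $\pm\cC_x$, $x\in M$, is contained in another one.

\smallskip
\emph{Step 5. Conclusion.}

Denote the point and the sign of Step 4 by $\pi_u(z)$ and $\eps_u(z)$. Let $(u_n,z_n)\to(u,z)$, and consider any subsequence along which $\eps_{u_n}(z_n)$ is a constant $\eps$ and $x_n=\pi_{u_n}(z_n)$ converges to some $x$. Let $\varphi\in\cC_x(u)$. For large $n$, the point $z_n$ is a maximum point of $\Delta_{u_n}(\eps\varphi^{x_n})$. In the limit, $z$ is a maximum point of $\Delta_u(\eps\varphi)$. Hence $\eps\cC_x(u)\subset\eps_u(z)\cC_{\pi_u(z)}(u)$, and so $(x,\eps)=(\pi_u(z),\eps_u(z))$.

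Since $M$ is compact, this proves that $\pi_u(z)$ and $\eps_u(z)$ are continuous in $(u,z)$. The sign is then constant, because $U\times N$ is connected. With a constant sign, \eqref{eq:fibres} is a restatement of Step 4.
\end{proof}

\subsection{Proof of Lemma \ref{lem:injective}}

If $\pi_u$ were not injective, some $g_w$ would have to take two values at one point. To show this, we first read off values of $g_w$ from the extrema of $w-Tu$.

\begin{lemma}\label{lem:touch}
Let $u\in U$, $\varphi\in\cC_x(u)$ and $w\in V'$ with $\|w-Tu\|<\|\varphi\|/4$. If $w-Tu$ attains its maximum or its minimum at a point $z\in\pi_u^{-1}(x)$, then $g_w$ and $f_u$ agree at $\kappa_u(x)$.
\end{lemma}

\begin{proof}
We treat the case of a maximum. The other case follows by exchanging maxima and minima throughout. By \eqref{eq:fibres} we can choose $\psi\in\{\varphi/2,-\varphi/2\}$ such that $z$ is a maximum point of $-\Delta_u\psi$. Put $v=u+\psi$. Then $-\psi$ is admissible at $v$, and
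$$
\Delta_v(-\psi)=Tu-Tv=-\Delta_u\psi.
$$
Applying \eqref{eq:fibres} at $u$ and at $v$, we see that $\pi_v^{-1}(x)=\pi_u^{-1}(x)$, and that $Tu-Tv$ is constant on this set.

The point $z$ is a maximum point of $w-Tv=(w-Tu)+(Tu-Tv)$. Let $z'$ be a minimum point of $w-Tv$, and put $y=\pi_v(z')$. If $y=x$, then
$$
\|w-Tv\|=(w-Tu)(z)-(w-Tu)(z')<\|\varphi\|/4,
$$
whereas $\|w-Tv\|\ge\|\psi\|-\|w-Tu\|>\|\varphi\|/4$. So $y\ne x$.

By \eqref{eq:fibres} there is a function $\chi$, admissible at $v$ and peaked at $(x,y)$ or at $(y,x)$, such that $-\Delta_v\chi$ has a maximum at $z$ and a minimum at $z'$. Then
$$
\|w-T(v+\chi)\|=\|w-Tv\|+\|\chi\|.
$$
So $g_w$ is collinear with the elementary pair $(f_v,f_{v+\chi})$, one of whose poles is $\kappa_v(x)$. By Proposition \ref{prop:between}(a), $g_w$ and $f_v$ agree at $\kappa_v(x)$. Since $\dd_xv=\dd_xu$, the claim follows from (W1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:injective}]
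Suppose that $\pi_u^{-1}(x)$ contains at least two points, and put $a=\kappa_u(x)$. Composing $f_u$ on the right with a Hamiltonian flow that moves $a$, we find $u_n\to u$ in $U$ with
\begin{equation}\label{eq:moved}
f_{u_n}(a)\ne f_u(a).
\end{equation}
Put $x_n=\kappa_{u_n}^{-1}(a)$, so that $x_n\to x$. Choose $z_n\in\pi_{u_n}^{-1}(x_n)$. After passing to a subsequence, $z_n$ converges to some $z_*$. By assumption there is $z\in\pi_u^{-1}(x)$ with $z\ne z_*$.

Take a smooth $\eta:N\to[0,1]$ with $\eta(z)=1$ and $\eta=0$ near $z_*$. Take a smooth $\zeta:N\to[0,1]$ with $\zeta=0$ on $\{\eta\ge2/3\}$ and $\zeta=1$ on $\{\eta\le1/3\}$. Fix $\varphi\in\cC_x(u)$ and $0<c<\|\varphi\|/4$ such that $Tu+c\eta\in V'$. Let $r_n$ be the representative of $Tu_n-Tu$ with mean zero, and put
$$
w_n=Tu+c\eta+\zeta r_n.
$$
We have $r_n\to0$ in the $C^{\ell'}$-norm. So for large $n$ we have $w_n\in V'$, $|r_n|\le c/3$ and $\eta(z_n)=0$. For such $n$,
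\begin{itemize}
\item the function $w_n-Tu=c\eta+\zeta r_n$ is at most $c$, and equals $c$ at $z$;
\item the function $w_n-Tu_n=c\eta-(1-\zeta)r_n$ is nonnegative, and vanishes at $z_n$.
\end{itemize}
The oscillations of both functions tend to $c$. For large $n$ we can therefore apply Lemma \ref{lem:touch} at $u$ with $\varphi$, and at $u_n$ with $\varphi^{x_n}$. It gives $f_u(a)=g_{w_n}(a)=f_{u_n}(a)$, contradicting \eqref{eq:moved}.
\end{proof}

\section{The local push-forwards come from one symplectic or anti-symplectic map}\label{sec:global}

Let $\cU$, $\eps$, $\alpha_f$ and $\beta_f$ be as in Proposition \ref{prop:local}, so that $\Phi(f)=\beta_f\circ\alpha_f^{-1}$ for $f\in\cU$. The set $\cU$ could have many components. The next proposition compares the homeomorphisms at any two of its points.

\begin{proposition}\label{prop:dichotomy}
Let $f,g\in\cU$, $k=f^{-1}g$ and $a\in M$. Then
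$$
\alpha_f^{-1}(\alpha_g(a))\in\{a,k(a)\}\qquad\text{and}\qquad\beta_f^{-1}(\beta_g(a))\in\{a,k(a)\}.
$$
\end{proposition}

We postpone its proof and first deduce the main results.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix $f_0\in\cU$ and put $\theta=\alpha_{f_0}$. Let $\mathcal D$ be the set of $k\in f_0^{-1}\cU$ whose graph is transverse to the diagonal. This set is open, and each of its elements has finitely many fixed points. It is dense by the parametric transversality theorem, applied to compositions with the flows of finitely many Hamiltonian vector fields that span $TM$.

Let $k\in\mathcal D$. Since $\dim M\ge2$, the complement of the fixed point set of $k$ is connected and dense. So Proposition \ref{prop:dichotomy} and continuity give
$$
\alpha_{f_0k}\in\{\theta,\ \theta k\},\qquad\beta_{f_0k}\in\{\Phi(f_0)\theta,\ \Phi(f_0)\theta k\}.
$$
Two of the four combinations would give $\Phi(f_0k)=\Phi(f_0)$, which is impossible. The remaining two are
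\begin{align*}
(+)\qquad&\alpha_{f_0k}=\theta,&&\Phi(f_0k)=\Phi(f_0)\,\theta k\theta^{-1},\\
(-)\qquad&\alpha_{f_0k}=\theta k,&&\Phi(f_0k)=\Phi(f_0)\,\theta k^{-1}\theta^{-1}.
\end{align*}
Suppose that $(+)$ holds for some $k_+\in\mathcal D$ and $(-)$ holds for some $k_-\in\mathcal D$. Proposition \ref{prop:dichotomy}, applied to $f_0k_+$ and $f_0k_-$, gives $k_-(a)\in\{a,k_+^{-1}k_-(a)\}$ for all $a$. Then every point of $M$ is fixed by $k_-$ or by $k_+$, a contradiction. So there is a single sign $\eps_0$ with
\begin{equation}\label{eq:dense}
\Phi(f_0k)=\Phi(f_0)\,\theta k^{\eps_0}\theta^{-1}\qquad\text{for all }k\in\mathcal D.
\end{equation}
Every element of $G$ is a product of two elements of the open dense set $\mathcal D$. Hence $\theta G\theta^{-1}\subset G'$.

Next we show that $\theta$ is smooth, by the standard argument from the theory of isomorphisms between diffeomorphism groups \cite[Chapter 7]{Banyaga}. If $k_t$ is an autonomous Hamiltonian flow on $M$, then $\theta k_t\theta^{-1}$ is a continuous action of $\R$ on $N$ by smooth diffeomorphisms. By the theorem of Bochner and Montgomery \cite[Section 5.2]{MZ}, such an action is smooth as a map $\R\times N\to N$. Given $a\in M$, choose autonomous Hamiltonian flows $k^1,\dots,k^{2n}$ whose vector fields form a basis of $T_aM$. Then
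$$
(t_1,\dots,t_{2n})\mapsto k^1_{t_1}\cdots k^{2n}_{t_{2n}}(a)
$$
parametrizes a neighbourhood of $a$. Its composition with $\theta$ is $(\theta k^1_{t_1}\theta^{-1})\cdots(\theta k^{2n}_{t_{2n}}\theta^{-1})(\theta(a))$, which is smooth. So $\theta$ is smooth. Its rank is constant, because $G$ acts transitively and $\theta k=(\theta k\theta^{-1})\theta$. A smooth bijection of constant rank is a diffeomorphism.

The form $\theta^*\omega'$ is $G$-invariant. The stabilizer of $a$ in $G$ acts on $T_aM$ through the full linear symplectic group, whose invariant two-forms are the multiples of $\omega_a$. By transitivity, $\theta^*\omega'=\lambda\omega$ with a constant $\lambda\ne0$. Hence conjugation by $\theta$ is an isomorphism of topological groups $G\to G'$ that multiplies Hofer distances by $|\lambda|$.

Both sides of \eqref{eq:dense} are now continuous in $k$, from the $C^\infty$-topology to the metric $d'$. So \eqref{eq:dense} holds for all $k\in G$. Taking $k\ne\id$ close to $\id$, and using that $d$ and $d'$ are locally Hofer, we get $|\lambda|=1$. Finally, substitute $k=f_0^{-1}f$. If $\eps_0=1$, we obtain $\Phi(f)=\Phi(\id)\,\theta f\theta^{-1}$. If $\eps_0=-1$, we obtain $\Phi(f)=\Phi(\id)\,\theta_1f^{-1}\theta_1^{-1}$ with $\theta_1=\theta f_0^{-1}$.
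\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:recovery}]
Every isometry has the form \eqref{eq:form} by Theorem \ref{thm:general}. Conversely, translations and the inversion are isometries by bi-invariance. If $\theta^*\omega'=\pm\omega$ and $H_t$ generates $f$, then $\pm H_t\circ\theta^{-1}$ generates $\theta f\theta^{-1}$. So conjugation by $\theta$ is an isometry too.

For uniqueness, note that $g=\Phi(\id)$, and that $\eps$ is determined because $G$ is not abelian. The map $\theta$ is determined because distinct points of $M$ have distinct stabilizers in $G$, so that only the identity commutes with all of $G$. The corollary is an immediate consequence of the theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dichotomy}}

For $a\in M$, let $G_a$ be the set of elements of $G$ that can be joined to $\id$ by a continuous path in $G$ all of whose members fix $a$. The proposition follows from the next propagation lemma and the injectivity of the maps $\alpha_h$ and $\beta_h$.

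\begin{lemma}\label{lem:propagation}
If $f,g\in\cU$ and $f^{-1}g\in G_a$, then $\alpha_f(a)=\alpha_g(a)$ and $\beta_f(a)=\beta_g(a)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
Let $p\notin\{a,k(a)\}$. We have to show that $\alpha_g(a)\ne\alpha_f(p)$ and $\beta_g(a)\ne\beta_f(p)$. We first construct $q\in G$ and an open neighbourhood $O$ of $p$ such that
\begin{equation}\label{eq:cutoff}
a\notin O,\qquad q^{-1}k\in G_a,\qquad q\in G_{p'}\ \text{ for all }p'\in O.
\end{equation}

Let $k_t$ be a Hamiltonian isotopy from $\id$ to $k$. The smooth curve $t\mapsto k_t(a)$ has nowhere dense image. So there is a Hamiltonian isotopy $m_s$ starting at $\id$, supported in a ball around $p$ that contains neither $a$ nor $k(a)$, such that $m_1^{-1}(p)$ is not on this curve. The trajectory of $a$ under $\tilde k_t=m_1k_tm_1^{-1}$ then avoids $p$. Multiply the Hamiltonian of $\tilde k_t$ by a function that equals $1$ near this trajectory and $0$ on an open neighbourhood $O$ of $p$. Let $q_t$ be the resulting isotopy, and put $q=q_1$.

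Every $q_t$ is the identity on $O$, and $q_t(a)=\tilde k_t(a)$. The path $q_t^{-1}\tilde k_t$, followed by the path $q^{-1}m_{1-s}\,k\,m_{1-s}^{-1}$, joins $\id$ to $q^{-1}k$ and fixes $a$ throughout. This proves \eqref{eq:cutoff}.

Since $\cU$ is open and dense, there are $l_n\to\id$ such that $l_nf$, $l_ng$ and $l_nfq$ all lie in $\cU$. Lemma \ref{lem:propagation} and \eqref{eq:cutoff} give
$$
\alpha_{l_nfq}=\alpha_{l_nf}\ \text{ on }O,\qquad\alpha_{l_nfq}(a)=\alpha_{l_ng}(a).
$$
The map $\alpha_{l_nfq}$ is injective and $a\notin O$, so $\alpha_{l_nf}^{-1}(\alpha_{l_ng}(a))\notin O$. By Proposition \ref{prop:local}(i) we may let $n\to\infty$, and we get $\alpha_f^{-1}(\alpha_g(a))\notin O$. The same argument applies to $\beta$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:propagation}}

Consider the graph on $G$ whose edges are the elementary pairs having $a$ as a pole. We check the assertion along one edge, and then we join $f$ to $g$ in this graph. The following observation supplies the edges.

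\begin{lemma}\label{lem:edges}
Let $a\in M$, and let $\cO$ be a neighbourhood of $\id$ in $G$. There are $h\in\cO$ and a neighbourhood $\cW\subset\cO$ of $\id$ such that $(k,h)$ is elementary with first pole $a$ for every $k\in\cW$ with $k(a)=a$.
\end{lemma}

\begin{proof}
Take $h=e(\varphi)$, where $\varphi$ is small and peaked, has maximum point $a$, and has nondegenerate Hessian at both extrema. Let $k=e(v)$ be close to $\id$ with $k(a)=a$. By (W2), $\dd_av=0$ and $\kappa_v(a)=a$. If $v$ is sufficiently $C^2$-small, then $\varphi-v$ is peaked, and its maximum point is its only critical point near $a$. This critical point is $a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:propagation}]
\emph{Step 1. One edge.} Let $f,g\in\cU$ form an elementary pair with poles $(a,b)$. Write $f=f_0e(u)$ and $g=f_0e(u+\varphi)$ with $\varphi$ peaked at $(x,y)$, and put $h_t=f_0e(u+t\varphi)$. For small $t>0$, the pairs $(f,h_t)$ and $(h_{1-t},g)$ are elementary with poles $(a,b)$, and
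$$
d(f,g)=d(f,h_t)+d(h_t,h_{1-t})+d(h_{1-t},g).
$$
By Proposition \ref{prop:local}(ii) at $f$ and at $g$, the images of these two pairs under $\Phi$ are elementary. Proposition \ref{prop:between}(b), applied in $G'$, shows that their dipoles agree:
\begin{equation}\label{eq:edge}
\eps(f)\big(\delta_{\alpha_f(a)}-\delta_{\alpha_f(b)}\big)=\eps(g)\big(\delta_{\alpha_g(a)}-\delta_{\alpha_g(b)}\big).
\end{equation}
Moreover, $\Phi(g)$ is collinear with $\Phi(f)$ and $\Phi(h_t)$. So $\Phi(g)$ and $\Phi(f)$ agree at $\alpha_f(a)$ by Proposition \ref{prop:between}(a). Consequently, if $\eps(f)=\eps(g)$, then
\begin{equation}\label{eq:agree}
\alpha_f(a)=\alpha_g(a)\qquad\text{and}\qquad\beta_f(a)=\beta_g(a).
\end{equation}

\smallskip
\emph{Step 2. In Step 1 the two signs are always equal.} Suppose that $\eps(f)\ne\eps(g)$. Then $\alpha_g(a)=\alpha_f(b)$ by \eqref{eq:edge}. Choose a neighbourhood $\cO$ of $\id$ such that $g\cO\subset\cU$ and $\eps$ is constant on $g\cO$. Take $h$ and $\cW$ from Lemma \ref{lem:edges}.

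Let $\tau$ be a diffeomorphism of $M$ with $\tau(x)=x$ and $\tau(y)\ne y$, so close to the identity that $\tilde g=f_0e(u+\varphi\circ\tau)$ is defined and lies in $g\cW$. The pair $(f,\tilde g)$ is elementary with poles $(a,\tilde b)$, where $\tilde b\ne b$. Since $\eps(\tilde g)\ne\eps(f)$, equation \eqref{eq:edge} gives $\alpha_{\tilde g}(a)=\alpha_f(\tilde b)$.

On the other hand, $\tilde g(a)=f(a)=g(a)$. So both $(g,gh)$ and $(\tilde g,gh)$ are elementary with first pole $a$, and the three elements $g,\tilde g,gh$ have the same sign. By \eqref{eq:agree}, $\alpha_g(a)=\alpha_{gh}(a)=\alpha_{\tilde g}(a)$. Hence $\alpha_f(b)=\alpha_f(\tilde b)$, which contradicts the injectivity of $\alpha_f$. Thus \eqref{eq:agree} holds for every elementary pair in $\cU$ with first pole $a$. By \eqref{eq:symmetries}, it also holds when $a$ is the second pole.

\smallskip
\emph{Step 3. Chains of edges.} Now let $f,g\in\cU$ with $f^{-1}g\in G_a$, and let $k_t$ be a path from $\id$ to $f^{-1}g$ that fixes $a$. Take $h$ and $\cW$ from Lemma \ref{lem:edges} with $\cO=G$. Choose a partition $(t_i)$ of $[0,1]$ with $k_{t_i}^{-1}k_{t_{i+1}}\in\cW$ for all $i$. Inserting $fk_{t_i}h$ between $fk_{t_i}$ and $fk_{t_{i+1}}$, we obtain a finite chain
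$$
f=F_0,\ F_1,\ \dots,\ F_J=g
$$
in which any two consecutive members form an elementary pair with $a$ as a pole.

The intermediate members need not lie in $\cU$. However, the set $\bigcap_{j}\cU F_j^{-1}$ is open and dense, so it contains a sequence $l_n\to\id$. Each translated chain $l_nF_0,\dots,l_nF_J$ lies in $\cU$, and its consecutive pairs have the same poles as before by \eqref{eq:symmetries}. Steps 1 and 2 give
$$
\alpha_{l_nf}(a)=\alpha_{l_ng}(a)\qquad\text{and}\qquad\beta_{l_nf}(a)=\beta_{l_ng}(a).
$$
Letting $n\to\infty$ and using Proposition \ref{prop:local}(i) completes the proof.
\end{proof}

\section*{AI Disclosure Statement}
This paper, including its proofs, was written by an AI language model.

\end{document}
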